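\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\bg}{\mathbf g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Instability of fat black rings]{On the radial instability of fat black rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The linearized vacuum Einstein equations on the five-dimensional black rings of Emparan and Reall are considered. It is proved that every fat ring has an exponentially growing mode which keeps both rotational symmetries, is smooth up to the future event horizon, decays at infinity, and is not pure gauge. Moreover, there are smooth compactly supported data whose evolution grows exponentially in every gauge. This settles, at the linear level, the radial instability conjectured by Arcioni and Lozano-Tellechea and by Elvang, Emparan and Virmani. No numerical computation enters the proof.
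\end{abstract}
\maketitle

\section{Introduction}

In \cite{ER02} Emparan and Reall found asymptotically flat vacuum black holes in five dimensions with horizon $S^1\times S^2$. These black rings form two branches, and for more than twenty years one of them has been expected to be unstable under perturbations which change the radius of the ring.

\medskip

\noindent
{\bf 1.}\, Let $R>0$ and $0<\nu<\lambda<1$, and put
\begin{gather*}
F(\xi)=1+\lambda\xi,\qquad G(\xi)=(1-\xi^2)(1+\nu\xi),\\
c_0=\frac{\sqrt{1-\lambda}}{1-\nu},\qquad c_1=\frac{\sqrt{\lambda(\lambda-\nu)(1+\lambda)}}{1-\nu}.
\end{gather*}
With angles $\phi,\psi$ of period $2\pi$, the metric is
\begin{equation}\label{ring}
\begin{aligned}
\bg={}&-\frac{F(y)}{F(x)}\Big(dt-c_1R\,\frac{1+y}{F(y)}\,d\psi\Big)^2\\
&+\frac{R^2F(x)}{(x-y)^2}\Big[\frac{dx^2}{G(x)}-\frac{dy^2}{G(y)}
+\frac{c_0^2G(x)}{F(x)}d\phi^2-\frac{c_0^2G(y)}{F(y)}d\psi^2\Big],
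\end{aligned}
\end{equation}
see \cite[Section 2.1]{EEV06}. On the exterior $\cM=\R\times\Sigma$ the pair $(x,y)$ ranges over
$$Q=\big([-1,1]\times(-1/\nu,-1]\big)\setminus\{(-1,-1)\}.$$
The horizon lies at $y=-1/\nu$ and infinity at $(-1,-1)$. The edges $x=\pm1$ and $y=-1$ are the {\em axes}, where $\partial_\phi$ and $\partial_\psi$ vanish, respectively. The axis $x=1$ is a disc spanning the ring. It carries a conical singularity unless
\begin{equation}\label{balance}
\lambda=2\nu/(1+\nu^2).
\end{equation}
The solutions with \eqref{balance} are the {\em equilibria}, that is, the black rings proper. They are called {\em thin} if $\nu<1/2$ and {\em fat} if $\nu>1/2$. At fixed angular momentum the horizon area has a turning point at $\nu=1/2$.

The problem is to find exponentially growing solutions $h$ of
\begin{equation}\label{lin}
D\Ric_{\bg}(h)=0\quad\text{on }\cM
\end{equation}
which are not {\em pure gauge}, i.e.\ not of the form $\cL_\xi\bg$ with a smooth vector field $\xi$.

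\medskip

\noindent
{\bf 2.}\, Arcioni and Lozano-Tellechea \cite{AL05} predicted the instability of fat rings from the turning point. Elvang, Emparan and Virmani \cite{EEV06} used the singular rings with \eqref{balance} violated to define a heuristic potential for the radius, and found that all fat rings sit at its maxima. Figueras, Murata and Reall \cite{FMR11} computed numerically initial data near fat rings which violate a local Penrose inequality. Further numerical evidence for instabilities of black rings is given in \cite{FKT16,SW15}.

There are also general criteria. Hollands and Wald \cite{HW13} showed that a perturbation of negative canonical energy cannot become stationary, and \cite{ScW14} relates turning points to thermodynamic instability in their vicinity. Prabhu and Wald \cite{PW15} proved exponential growth, provided the perturbation of negative energy is the time derivative of another solution. For specific spacetimes, Benomio \cite{Ben21} proved that scalar waves on a class of black rings decay at best logarithmically, and Collingbourne \cite{Col21} proved the instability of the five-dimensional Schwarzschild black string. We know of no earlier proof of exponential growth for any fat ring.

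Here we prove it for all of them. {\em For each $\nu\in(1/2,1)$ there is $s_0>0$ such that \eqref{lin} has a solution with time dependence $e^{s_0t}$ which is invariant under both rotations, is smooth up to the future horizon, is square integrable in space with all its derivatives, and is not pure gauge.} The full statement is Theorem \ref{main}.

\medskip

\noindent
{\bf 3.}\, The strategy is taken from the work of Pr\"uss, Simonett and Wilke \cite[Section 4]{PSW16} on Stefan problems with variable surface energy. They eliminate the bulk by solving an elliptic problem, and obtain a family of symmetric operators on the interface which depends on the growth rate. At rate zero, the derivative of the energy along the curve of equilibria decides whether there is a negative direction. The rate at which positivity is regained is then an eigenvalue.

For the ring, the disc and the horizon take the place of the interface. We differentiate the singular family of \cite{EEV06}, and remove the conical defect by a conformal change of the two-dimensional orbit space. The Hamiltonian constraint requires the logarithm of this factor to be harmonic. The energy of the resulting perturbation then reduces to an integral over the disc and the horizon, see \eqref{limit}. It is negative for all fat rings, and the derivative of the area along the equilibria supplies the sign. We also show that every symmetric time-even perturbation with compactly supported data is a time derivative, which removes the proviso of \cite{PW15} in our setting.

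Other ideas are borrowed as well. The splitting of the energy and Lemma \ref{kinetic} are due to \cite{PW15}; the energy principle behind them goes back to \cite{LMP65}. The role of the two-dimensional conformal factor is familiar from \cite{Bri59}, and the localized correction of constraints from \cite{Cor00}. Lemma \ref{resolvent} follows the approach of \cite{Vas13,War15}.

\medskip

\noindent
{\bf 4.}\, The result is linear. We do not determine the number of growing modes, and we make no claim for $\nu\le1/2$ or for rings with two angular momenta.

\medskip

Section 2 collects the geometry, the canonical energy and the thermodynamic derivatives. The trial perturbation is built in Section 3. In Section 4 it is approximated by smooth compactly supported data, and the energy is computed. Section 5 contains the main theorem and its proof.

\section{Energy, Area and Equilibria}

\noindent
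{\bf (a)}\, Write \eqref{ring} as
$$\bg=-N^2dt^2+q+e^{2A}d\phi^2+e^{2B}(d\psi-\omega\,dt)^2,$$
where $q$ is the part in $dx,dy$. Let $g$ and $K$ be the metric and the second fundamental form of $\Sigma=\{t=0\}$. Let $\bar Q$ be $Q$ together with the horizon edge, and set $U=A+2B$. We use the following standard properties of \eqref{ring}; see \cite{CC10,EEV06,ER02}. Apart from smoothness across the disc they do not need \eqref{balance}, and everything depends smoothly on the parameters.

The functions $e^{2A}/(1-x^2)$, $-e^{2B}/(1+y)$ and $N^2/(1+\nu y)$ are smooth and positive on $\bar Q$. The function $\omega$ is smooth on $\bar Q$ and constant on the horizon. In the coordinate $\sqrt{1+\nu y}$, the metric $g$ extends smoothly by reflection across the bifurcation surface $\Gamma\cong S^1\times S^2$. On $\Gamma$, the surface gravity $|dN|=\kappa$ is a positive constant and $\nabla^2N=0$. Near infinity define $r_1,r_2$ and $r^2=r_1^2+r_2^2$ by
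$$(1+x,\,-1-y)=2R^2\,\frac{1-\lambda}{1-\nu}\,\frac{(r_1^2,\,r_2^2)}{r^4}.$$
In the coordinates $(r_1e^{i\phi},r_2e^{i\psi})\in\R^4$ we have $g_{ij}-\delta_{ij},\,N-1,\,r\omega=O(r^{-2})$ and $K=O(r^{-3})$, and each derivative gains a factor $r^{-1}$. We extend $r$ to a function $r\ge1$ on $\Sigma$, and denote by $n$ the distance to $\Gamma$.

Fix a smooth nondecreasing $\vartheta$ with $\vartheta=0$ on $(-\infty,-2]$ and $\vartheta=1$ on $[-1,\infty)$. For large $j$ we use the cut-off functions
$$\chi_j=\vartheta(j^{-1}\log n)\,\vartheta(-r/j).$$
Near $\Gamma$ their derivatives in $n$ are supported in $e^{-2j}\le n\le e^{-j}$, and
\begin{equation}\label{cutoff}
|\chi_j'|+n|\chi_j''|\le \frac C{jn},\qquad \int n\,(|\chi_j'|+n|\chi_j''|)^2\,dn\le \frac Cj.
\end{equation}

\medskip

\noindent
{\bf (b)}\, A tensor is called {\em invariant} if it is preserved by both rotations and by $\phi\mapsto-\phi$. A tensor on $\Sigma$ is {\em polar} if in addition it is preserved by $\psi\mapsto-\psi$. Since $1-x^2$ and $-1-y$ are squares of radial coordinates at the axes, Whitney's theorem on even functions identifies the smooth polar functions and one-forms on $\Sigma$ with the smooth functions and one-forms on $Q$.

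With $L=c_0^2R^2$, the Weyl coordinates are
$$\rho=Ne^{A+B}=\frac{L\sqrt{-G(x)G(y)}}{(x-y)^2},\qquad
z=\frac{L(1-xy)(2+\nu(x+y))}{2(x-y)^2}.$$
They map the interior of $(Q,q)$ conformally onto the half plane $\rho>0$; see \cite{Har04}. The horizon and the disc become the intervals $H=(-\nu L/2,\nu L/2)$ and $D=(\nu L/2,L/2)$ of the $z$-axis. Their lengths are
$$\ell_H=\nu L,\qquad \ell_D=(1-\nu)L/2.$$
As $|dz|=|d\rho|=\kappa e^{A+B}$ on $\Gamma$, the area element of $\Gamma$ is $\kappa^{-1}dz\,d\phi\,d\psi$. For a suitable orientation, the Hodge operator of $q$ satisfies
\begin{equation}\label{star}
\rho*dx=\frac{LG(x)}{(x-y)^2}\,dy,\qquad \rho*dy=\frac{LG(y)}{(x-y)^2}\,dx.
\end{equation}

\medskip

\noindent
{\bf (c)}\, For any polar metric $g=q+e^{2A}d\phi^2+e^{2B}d\psi^2$ and any function $Y$ on $Q$, consider the symmetric product
$$K(g,Y)=e^{-A-B}(*dY)\,d\psi.$$
It is trace free and divergence free, so the momentum constraint holds. The Hamiltonian constraint is the vanishing of
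\begin{equation}\label{ham}
\begin{aligned}
\cH(g,Y):=|K|^2-R_g={}&-R_q+2\Delta_q(A+B)+|dA|^2+|dB|^2\\
&+|d(A+B)|^2+\tfrac12e^{-2U}|dY|^2.
\end{aligned}
\end{equation}
The data of \eqref{ring} are of this form, with $dY=\pm N^{-2}e^{2B}\rho*d\omega$. By \eqref{star}, this $Y$ is smooth on $\bar Q$ and constant on each axis, and $\partial_yY=0$ on $y=-1$. We normalize $Y=0$ on $x=1$ and $y=-1$. By Komar's formula, the value on $x=-1$ is a fixed multiple of the angular momentum $J$.

A {\em pair} is a variation $\gamma=(k,\eta)$ of $(g,Y)$ with $k$ polar and $\eta=e^{2U}\upsilon$. Its regularity always means that of $(k,\upsilon)$ on $\Sigma$. A smooth pair gives a smooth variation of $K(g,Y)$. Indeed, $\rho*d\eta$ is divisible by $e^{2U}$ by \eqref{star}, and the vector density $K(\partial_\psi,\cdot)^\sharp dv_g$ does not depend on the metric. We set
$$[\gamma]=|\nabla k|+r^{-1}|k|+e^{-U}|d\eta|,\qquad \|\gamma\|=\|[\gamma]\|_{L_2(\Sigma)}.$$
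Let $\cP$ be the linearization of $\cH$ at the ring, and let $\cD$ be the space of smooth pairs with compact support in $\Sigma$ and $\cP\gamma=0$.

\medskip

\noindent
{\bf (d)}\, Fix an equilibrium. Let $\cS$ be the space of smooth invariant solutions of \eqref{lin} whose support meets each slab $|t|\le t_0$ in a compact subset of $\cM$. Let $\tau_t$ be the pull back by time translation and $T=\cL_{\partial_t}$. The isometry $\iota:(t,\psi)\mapsto(-t,-\psi)$ splits $\cS$ into an even part $\cS_+$ and an odd part $\cS_-$, and $T$ maps each into the other.

We recall three facts from the Hamiltonian formulation; see \cite{FH13,HW13}. First, smooth compactly supported solutions of the linearized constraints are data of solutions of \eqref{lin} with the above support property. Second, if $(k,\varpi)$ denotes the variation of the metric and of the ADM momentum induced by $h$ on a slice, then
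$$\Omega(h,h')=\int_\Sigma(\varpi\cdot k'-\varpi'\cdot k)$$
is independent of the slice for $h,h'\in\cS$, and $\Omega(\cL_\xi\bg,h')=0$ for every smooth $\xi$. Third, by stationarity $(g,K)$ is a critical point, under compactly supported variations, of
$$\mathsf H(g',K')=\int_\Sigma\big\{N(|K'|^2-(\tr K')^2-R_{g'})+2\omega\dv(K'-g'\tr K')(\partial_\psi)\big\}dv_{g'},$$
and the {\sf canonical energy}
$$\cE(h,h'):=\Omega(h,Th'),\qquad h,h'\in\cS,$$
is the Hessian of $\mathsf H$ applied to the data of $h$ and $h'$.

Thus $\cE$ is symmetric and $\tau_t$-invariant. Since $\iota$ reverses both $\Omega$ and $T$, the spaces $\cS_\pm$ are orthogonal for $\cE$. We abbreviate $\cE(h)=\cE(h,h)$.

On the data in (c), $\mathsf H$ reduces to $\cV_N=\int N\cH\,dv_g$. Let $\cU$ be the Hessian of $\cV_N$ at the ring. Solving the Cauchy problem and averaging over the symmetries, we obtain for each $\gamma\in\cD$ a solution
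\begin{equation}\label{even}
h\in\cS_+\quad\text{with}\quad\cE(h)=\cU(\gamma,\gamma).
\end{equation}
Criticality means $\cP^*N=0$. This identifies the coefficient of order zero in $k$, and with $\bar k=k-g\tr k$ we get
\begin{equation}\label{P}
\cP\gamma=-\dv\dv\bar k+N^{-1}\langle\nabla^2N,\bar k\rangle+\langle dY,d\upsilon+2\upsilon\,dU\rangle .
\end{equation}
The coefficients are smooth on $\Sigma\cup\Gamma$. One integration by parts in the second variation of the scalar curvature gives
\begin{equation}\label{U}
\cU(\gamma,\gamma')=\int_\Sigma\big\{N\mathfrak a(\gamma,\gamma')+\mathfrak b(k,\nabla k')+\mathfrak b(k',\nabla k)\big\}\,dv .
\end{equation}
Here $|\mathfrak a(\gamma,\gamma')|\le C[\gamma][\gamma']$, and $\mathfrak b$ is a sum of contractions with $\nabla N$. We use \eqref{U} for pairs in $H^1_{\rm loc}$ whenever one of them has compact support.

\medskip

\noindent
{\bf (e)}\, The energy of odd solutions is of kinetic type. This is the positivity theorem of \cite{PW15}; we include a proof for our class of solutions.

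\begin{lemma}\label{kinetic}
$\cE(p)\ge0$ for all $p\in\cS_-$.
\end{lemma}

\begin{proof}
Under $\psi\mapsto-\psi$, the variation $k$ of $g$ is odd and that of $K$ is even. Such a $k$ vanishes on $y=-1$, so by (b) it equals $2e^{2B}a\,d\psi$ with a smooth one-form $a$ on $Q$. Let $\Theta_\ve$ be the substitution $d\psi\mapsto d\psi+\ve a$. The data of $p$ are tangent to a curve $(\Theta_\ve g,\Theta_\ve(K+\ve\varkappa))$ with $\varkappa$ polar.

Along this curve the volume form is constant, and the scalar curvature is $R_g-\frac14\ve^2e^{2B}(da)_{ij}(da)^{ij}$. The term with $\omega$ in $\mathsf H$ vanishes, because the vector field $(K'-g'\tr K')(\partial_\psi,\cdot)^\sharp$ changes only by an invariant multiple of $\partial_\psi$. As $\langle K,\varkappa\rangle=0$, we find
\begin{equation}\label{kin}
\cE(p)\ge-2\int_\Sigma N(\tr\varkappa)^2dv.
\end{equation}
Note that $\tr\varkappa$ is the variation of the mean curvature.

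Let $\mathbf n$ be the future unit normal of the slices, and let $v\in C_c^\infty(\Sigma)$ be invariant. Adding $\cL_{v\mathbf n}\bg\in\cS_-$ to $p$ leaves $\cE(p)$ unchanged, and adds $(\Delta-|K|^2)v$ to $\tr\varkappa$. By the Lax--Milgram lemma there is an invariant $v_0$, smooth up to $\Gamma$, with
$$(\Delta-|K|^2)v_0=-\tr\varkappa,\qquad v_0|_\Gamma=0,\qquad \nabla v_0,\ v_0/r\in L_2 .$$
For $v=\chi_jv_0$ the new trace is $2\langle d\chi_j,dv_0\rangle+v_0\Delta\chi_j$. By \eqref{cutoff} it tends to zero in $L_2(N\,dv)$, and \eqref{kin} gives the claim.
\end{proof}

\noindent
{\bf (f)}\, Next we show that every even solution is a time derivative.

\begin{lemma}\label{primitive}
$T\cS_-=\cS_+$.
\end{lemma}

\begin{proof}
Let $h\in\cS_+$, and define $p_0$ by $Tp_0=h$ and $p_0|_{t=0}=0$. Then $Z=D\Ric(p_0)$ is stationary, invariant and odd, with compact support in $\Sigma$. Its only components are $Z_{Ix},Z_{Iy}$ with $I\in\{t,\psi\}$. In particular $Z$ is trace free, hence divergence free by the Bianchi identity. Therefore the smooth one-forms $Z(\partial_I,\cdot)$ on $Q$ satisfy
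$$\rho*Z(\partial_I,\cdot)=dw_I$$
for some functions $w_I$. By \eqref{star}, $w_I$ is constant along the axes. It is also constant near the horizon and near infinity. The union of these sets is connected, so we may take $w_I=0$ on it. Moreover $\partial_yw_\psi=0$ on $y=-1$, since $\partial_\psi$ vanishes there. Hence $e^{-2A-2B}w_t$ and $e^{-2U}w_\psi$ belong to $C_c^\infty(Q)$.

For smooth one-forms $a^t,a^\psi$ on $Q$, the tensor $p_1=2\sum_I\bg(\partial_I,\cdot)\,a^I$ is smooth, stationary, invariant and odd. It arises from $dt\mapsto dt+\ve a^t$, $d\psi\mapsto d\psi+\ve a^\psi$. The Kaluza--Klein formula for the mixed Ricci components reads
$$\rho*D\Ric(p_1)(\partial_I,\cdot)=\pm\tfrac12\,d\big(\rho\,\bg_{II'}*da^{I'}\big),$$
with summation over $I'$ and a fixed sign. So $p_0+p_1$ solves \eqref{lin} as soon as
$$da^{I}=\mp2\,\bg^{II'}w_{I'}\,\rho^{-1}dv_q=:f^I\,dx\wedge dy .$$
We have $\rho^{-1}dv_q=c_0^{-2}F(x)|G(x)G(y)|^{-1}dx\wedge dy$. Also, the only singular term in $\bg^{II'}$ is the summand $e^{-2B}$ of $\bg^{\psi\psi}$. Thus $f^I\in C_c^\infty(Q)$. The forms $a^I=\big(\int_{-1}^xf^I(x',y)\,dx'\big)dy$ are smooth and have compact support in $Q$. With this choice $p=p_0+p_1\in\cS_-$ and $Tp=h$.
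\end{proof}

\noindent
{\bf (g)}\, Finally we drop \eqref{balance} and keep $J$ fixed. On the disc $|de^A|_q=e^{-b}$, where
$$b=\frac12\log\frac{1+\lambda}{1-\lambda}-\log\frac{1+\nu}{1-\nu}$$
measures the conical defect. Let $e^\alpha$ be the area of $\Gamma$. By \cite[(2.7), (2.10)]{EEV06},
$$J=\frac{\pi R^3}{2}\frac{\sqrt{\lambda(\lambda-\nu)(1+\lambda)}}{(1-\nu)^2},\qquad
e^\alpha=8\pi^2R^3\frac{\nu^{3/2}\sqrt{\lambda(1-\lambda^2)}}{(1-\nu)^2(1+\nu)}.$$
Eliminating $R$, we get up to constant factors
$$e^{2\alpha}\propto\frac{\nu^3(1-\lambda)}{(1+\nu)^2(\lambda-\nu)},\qquad
L^3\propto\frac{(1-\lambda)^3}{(1-\nu)^2\lambda(\lambda-\nu)(1+\lambda)}.$$
We use $(\nu,b)$ as parameters, so that $\partial_b\lambda=1-\lambda^2$. On the curve of equilibria $b=0$ we have $e^{2\alpha}\propto\nu^2(1-\nu)(1+\nu)^{-3}$ and $L\propto\nu^{-2/3}(1-\nu)/(1+\nu)$. Therefore, at $b=0$,
\begin{equation}\label{derivatives}
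\begin{aligned}
\partial_\nu\alpha&=\frac{1-2\nu}{\nu(1-\nu^2)},&\partial_b\alpha&=-\frac{1+\nu}{2\nu},\\
\partial_\nu\log L&=-\frac2{1-\nu^2}-\frac2{3\nu},\quad&\partial_b\log L&=-\frac{\nu^2+8\nu+3}{6\nu}.
\end{aligned}
\end{equation}
A dot will denote the derivative at $\ve=0$ along a curve of parameters.

\begin{lemma}\label{thermo}
Let $1/2<\nu<1$ and $\beta\ge0$. There is a curve through $(\nu,0)$ with $\dot b=-1$ and $\dot\alpha=-\beta$. It satisfies $\dot\ell_H<0$ and $\dot\ell_D<0$.
\end{lemma}

\begin{proof}
By \eqref{derivatives} the two conditions mean
$$\dot\nu=\frac{(1-\nu^2)(2\nu\beta+1+\nu)}{2(2\nu-1)}.$$
Inserting this into $\ell_H=\nu L$ and $\ell_D=(1-\nu)L/2$ yields
\begin{align*}
\dot\ell_H&=-\frac{L}{6(2\nu-1)}\big[2\nu(\nu^2+6\nu-1)\beta+(1-\nu)(\nu^2+9\nu+2)\big],\\
\dot\ell_D&=-\frac{L(1-\nu)}{12\nu(2\nu-1)}\big[2\nu(\nu^2+9\nu+2)\beta+5+13\nu-5\nu^2-\nu^3\big].
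\end{align*}
Both brackets are positive.
\end{proof}

\section{Transformation to a Fixed Orbit Space}

From now on the ring is fat. Let $\sigma$ be the bounded harmonic function on $\{\rho>0\}$ with
\begin{equation}\label{sigma}
\sigma=1\ \text{ on }D,\qquad \partial_\rho\sigma=0\ \text{ on }H,\qquad\sigma=0\ \text{ on the other two axes}.
\end{equation}
Explicitly, write $z+i\rho=\frac{\nu L}4(\zeta+\zeta^{-1})$ with $|\zeta|>1$, and let $\zeta_0>1$ solve $\zeta_0+\zeta_0^{-1}=2/\nu$. Then
$$\sigma=\frac1\pi\arg\frac{\zeta-\zeta_0}{\zeta-\zeta_0^{-1}}\in[0,1].$$
At infinity $\sigma=O(r^{-2})$ and $|d\sigma|=O(r^{-3})$. Near the centre $(x,y)=(1,-1)$ of the disc we have $|d\sigma|\le C/r_c$, where $r_c$ is the distance to the centre.

Near the horizon edge we use Fermi coordinates $(n,\theta)\in[0,3n_0]\times[0,\theta_1]$ for $q$, with $\theta$ the arc length on that edge. The metric $q$ extends smoothly by reflection across all edges, so the axes are the lines $\theta=0$ and $\theta=\theta_1$. Smooth functions on $\bar Q$ are smooth in $(n,\theta)$ and even in $n$. By \eqref{sigma} and the reflection principle, the same holds for $\sigma$.

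Let $\beta\ge0$ be the mean value of $\sigma$ over $H$ with respect to $dz$, and take the curve of Lemma \ref{thermo}. Its orbit spaces $\bar Q_\ve$ vary with $\ve$. Choose a smooth family of diffeomorphisms $\Psi_\ve:\bar Q\to\bar Q_\ve$ of manifolds with corners which preserve $(r_1,r_2)$ near infinity, with $\Psi_0$ the identity. Let $\gamma_0=(k_0,\eta_0)$ be the derivative of $\Psi_\ve^*(g_\ve,Y_\ve)$.

Since $J$ is fixed, Section 2(c) shows that $e^{-2U}\eta_0$ is smooth on $\bar Q$. In the orthonormal frame $e_x,e_y,e_\phi,e_\psi$ along the coordinate lines, the diagonal entries of $k_0$ are smooth on $\bar Q$. The entry $(k_0)_{xy}$ is $|G(x)G(y)|^{1/2}$ times a smooth function. Differentiating the cone angles gives
\begin{equation}\label{cone}
(k_0)_{xx}-(k_0)_{\phi\phi}=\begin{cases}2\dot b=-2,&x=1,\\0,&x=-1,\end{cases}
\qquad (k_0)_{yy}=(k_0)_{\psi\psi}\ \text{ on }y=-1 .
\end{equation}
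Thus adding $2\sigma q$ to $k_0$ removes the conical defect.

We also want to keep the area element of $\Gamma$ fixed. The function $m_\Gamma=\frac12\tr_\Gamma k_0+\sigma$ has mean value $\dot\alpha+\beta=0$ on $\Gamma$. On the horizon edge, $e^{A+B}$ has simple zeros at $\theta=0,\theta_1$. Hence
$$X^\theta(\theta)=-e^{-A-B}\int_0^\theta e^{A+B}m_\Gamma\,d\theta'\qquad(n=0)$$
is smooth on $[0,\theta_1]$ and vanishes at both ends. Put $X=\vartheta(-n/n_0)X^\theta\partial_\theta$, and define
\begin{equation}\label{trial}
\gamma_1=\gamma_0+(\cL_Xg,XY),\qquad \gamma_*=(k_*,\eta_*)=\gamma_1+(2\sigma q,0).
\end{equation}
By construction,
\begin{equation}\label{area}
\tr_\Gamma k_*=0\quad\text{on }\Gamma.
\end{equation}
The pair $\gamma_1$ is the derivative of the family pulled back by $\Psi_\ve\circ\exp(\ve X)$. The symbols $\dot N,\dot\rho,\dot z$ will refer to this pull back.

\begin{lemma}\label{properties}
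The pair $\gamma_*$ has the following properties.
\begin{itemize}
\item[(a)] $\gamma_*$ and $\dot N$ belong to $H^1_{\rm loc}(\Sigma)$, and $\|\gamma_*\|<\infty$. Moreover $|k_*|+e^{-U}|\eta_*|\le Cr^{-2}$, and $[\gamma_*]=O(r^{-3})$ at infinity.
\item[(b)] $\cP\gamma_*=0$ on $\Sigma$.
\item[(c)] $\cP(\chi_j\gamma_*)=e_j'+e_j''$, where $e_j'$ is supported in $e^{-2j}\le n\le e^{-j}$ and $e_j''$ in $j\le r\le2j$. We have $|e_j'|\le C/j$ and $|e_j''|\le C/j^4$, and both are orthogonal to $N$ in $L_2(\Sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On bounded sets, the only unbounded connection coefficients of the frame are $e_xA=O(e^{-A})$ and $e_yB=O(e^{-B})$. So $|\nabla k|$ is controlled there by the frame components of $k$, their gradients, and
$$e^{-A}\big(|k_{xx}-k_{\phi\phi}|+|k_{xy}|\big)+e^{-B}\big(|k_{yy}-k_{\psi\psi}|+|k_{xy}|\big).$$
For $k_0+2\sigma q$ the two parentheses vanish on the respective axes, by \eqref{sigma} and \eqref{cone}. For $\cL_Xg$ they vanish because $X^\theta$ does; both diagonal entries then equal $2\vartheta\,\partial_\theta X^\theta$. Hence $|\nabla k_*|\le C(1+1/r_c)$ on bounded sets, which is square integrable. The axes have codimension two, and $k_*$ is bounded, so $k_*\in H^1_{\rm loc}$. The functions $e^{-2U}\eta_*$ and $\dot N$ are Lipschitz on bounded sets; here we use that $XY$ vanishes to second order in $\theta$ at the axes.

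At infinity, $k_0$ decays as claimed by Section 2(a). So does $\sigma q$, since $\sigma$ vanishes on the axes there. Also $e^{-U}|d\eta_*|\le C(|\dot K|+|k_0||K|)=O(r^{-3})$. As $e^U\sim r_1r_2^2$, integration from the nearer axis at constant $r$ gives $e^{-U}\eta_*=O(r^{-2})$.

(b) Off the axes $\cP\gamma_1=0$, since the whole family satisfies the constraints. By \eqref{ham}, for arbitrary data $(g,Y)$,
\begin{equation}\label{conformal}
q\mapsto e^{2\ve\sigma}q\quad\text{changes }\ \cH\,dv_q\ \text{ by }\ 2\ve\,\Delta_q\sigma\,dv_q .
\end{equation}
As $\sigma$ is harmonic, $\cP\gamma_*=0$ off the axes. But $\cP\gamma_*\in H^{-1}_{\rm loc}$, and the axes have capacity zero. Thus $\cP\gamma_*=0$ on $\Sigma$.

(c) By (b) and \eqref{P},
$$\cP(\chi_j\gamma_*)=-2\dv\bar k_*(\nabla\chi_j)-\langle\bar k_*,\nabla^2\chi_j\rangle+e^{-2U}\eta_*\langle dY,d\chi_j\rangle .$$
The bound for $e_j''$ follows from (a). Near $\Gamma$, the function $\bar k_*(\partial_n,\partial_n)$ is smooth in $(n,\theta)$ and even in $n$. It vanishes at $n=0$ by \eqref{area}, so it is $O(n^2)$. The function $\bar k_*(\partial_n,\partial_\theta)=k_0(\partial_n,\partial_\theta)$ is smooth, and vanishes at $n=0$ and on the axes. Together with $\nabla^2n=O(n)$ this gives $\dv\bar k_*(\partial_n)=O(n)$. Since also $\partial_nY=O(n)$, we obtain from \eqref{cutoff}
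$$|e_j'|\le C(n|\chi_j'|+n^2|\chi_j''|)\le C/j.$$
Finally, use different indices in the two factors of the cut-off. Then $\cP^*N=0$ gives $\int N(e_i'+e_j'')\,dv=0$ for all large $i,j$. Letting $i\to\infty$, we see that $e_j''$ is orthogonal to $N$, and then so is $e_i'$.
\end{proof}

\section{The Second Variation at Equilibria}

\subsection{The Linearized Constraint}
We write $Pk=\cP(k,0)$. All functions and tensors in this subsection are polar. Let $O\subset\Sigma$ be a bounded, connected, invariant open set with smooth boundary, which may have $\Gamma$ as a boundary component.

\begin{lemma}\label{solve}
The following assertions hold.
\begin{itemize}
\item[(a)] For each integer $m\ge0$, $P$ maps $H_0^{m+2}(O)$ onto $\{e\in H^m_0(O):e\perp N\}$.
\item[(b)] Let $O=\{\delta<n<n_0\}$ with $\delta$ small, or $O=\{j<r<2j\}$ with $j$ large. For $e\in L_2(O)$ with $e\perp N$ there is $k\in H^2_0(O)$ with $Pk=e$ and $\|(k,0)\|\le C\|re\|_{L_2}$. The constant does not depend on $\delta$ or $j$.
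\item[(c)] Each pair $\gamma\in H^1$ with compact support in $\Sigma$ and $\cP\gamma=0$ is an $H^1$-limit of elements of $\cD$ with supports in a fixed compact set.
\end{itemize}
\end{lemma}

\begin{proof}
We use the lemma of J.-L.~Lions: for any integer $l$, if $u$ and $\nabla u$ belong to $H^{l-1}(O)$, then $u\in H^l(O)$; see \cite{AG94}. Up to an invertible algebraic map, $P^*u$ equals $\nabla^2u-uN^{-1}\nabla^2N$. Applying the lemma twice, we get
\begin{equation}\label{lions}
u\in H^{l-1}(O),\ P^*u\in H^{l-2}(O)\quad\Longrightarrow\quad u\in H^l(O).
\end{equation}
The closed graph theorem gives the corresponding estimate.

(a) By \eqref{lions} and compact embedding, $P^*:H^{-m}\to H^{-m-2}$ has closed range. It remains to find its kernel. If $P^*u=0$, then $u$ is smooth, and the $\phi\phi$ and $\psi\psi$ components of $\nabla^2u=uN^{-1}\nabla^2N$ read
$$\langle dA,d(u/N)\rangle=\langle dB,d(u/N)\rangle=0 .$$
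The form $dA\wedge dB$ is real analytic in the interior of $Q$. It is not identically zero, by the asymptotics at infinity. Hence $u/N$ is constant.

(b) Assertion (a) holds for $O=\{0<n<n_0\}$. By the same proof it holds for the Euclidean annulus $\{1<r<2\}$ with $N=1$. In both cases the map $(k,c)\mapsto Pk+c$ from $H_0^2\times\R$ to $L_2$ is onto. Rescale the domains in (b) to these two. The resulting operators converge in norm as $\delta\to0$ or $j\to\infty$, so they have uniformly bounded right inverses. If $e\perp N$, pairing with $N$ shows $c=0$. Scaling back gives the estimate.

(c) Choose $O$ containing the support of $\gamma$, with compact closure in $\Sigma$. Let $\cD_m$ be the kernel of $\cP$ in $H_0^m(O)$. We claim that $\cD_{m+1}$ is dense in $\cD_m$ for $m\ge1$. Suppose $\Phi\in H^{-m}(O)$ vanishes on $\cD_{m+1}$. By (a), $\cP:H_0^{m+1}\to H_0^{m-1}$ has closed range, so $\Phi=\cP^*u$ with $u\in H^{1-m}(O)$. Then \eqref{lions} gives $u\in H^{2-m}(O)$. Therefore $\Phi$ vanishes on $\cD_m$, and the claim follows.

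Start from $\gamma\in\cD_1$, and pass from $\cD_m$ to $\cD_{m+1}$ with an error below $2^{-m}\ve$ in $H^m$. The sequence converges in every $H_0^m(O)$. Its limit lies in $\cD$ and is $\ve$-close to $\gamma$ in $H^1$.
\end{proof}

\subsection{Reduction to the Boundary}
We can now compute the energy.

\begin{theorem}\label{negative}
Let $1/2<\nu<1$. There are $\gamma^j\in\cD$ such that
\begin{equation}\label{limit}
\lim_{j\to\infty}\cU(\gamma^j,\gamma^j)=8\pi^2\Big\{\dot\ell_D+\beta\dot\ell_H-\int_H(\sigma-\beta)^2dz\Big\}<0 .
\end{equation}
Consequently there is $p\in\cS_-$ with $\cE(Tp)<0$.
\end{theorem}

\begin{proof}
(a) Remove the errors $e_j'$ and $e_j''$ of Lemma \ref{properties} by Lemma \ref{solve}(b), and then apply Lemma \ref{solve}(c). Since $\|re_j'\|_{L_2}+\|re_j''\|_{L_2}\le C/j$, we obtain
$$\gamma^j=\chi_j\gamma_*+\tilde\gamma^j\in\cD,\qquad\|\tilde\gamma^j\|\to0,$$
where $\tilde\gamma^j=(\tilde k^j,\tilde\eta^j)$ has compact support in $\Sigma$.

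(b) We show that
$$\cU(\gamma^j,\gamma^j)-\cU(\gamma_*,\gamma^j)=\cU\big((\chi_j-1)\gamma_*,\chi_j\gamma_*\big)+\cU\big(\tilde\gamma^j,(2\chi_j-1)\gamma_*+\tilde\gamma^j\big)$$
tends to zero. By \eqref{cutoff} and Lemma \ref{properties}(a),
$$\int N|d\chi_j|^2\big(|k_*|+e^{-U}|\eta_*|\big)^2dv\to0,\qquad\int_{\{0<\chi_j<1\}}[\gamma_*]^2dv\to0 .$$
This disposes of all terms with $\mathfrak a$ in \eqref{U}. In the first summand the terms with $\mathfrak b$ add up to
$$2(\chi_j^2-\chi_j)\,\mathfrak b(k_*,\nabla k_*)+\mathfrak b\big(k_*,d(\chi_j^2-\chi_j)\otimes k_*\big).$$
After an integration by parts, their integral is bounded by $C\int_{\{0<\chi_j<1\}}[\gamma_*]^2dv$. In the second summand, the only term not directly bounded by $C\|\tilde\gamma^j\|$ is $\int|\tilde k^j||\chi_j'|\,dv$ near $\Gamma$. By Hardy's inequality it is at most $\|\tilde k^j/n\|_{L_2}\|n\chi_j'\|_{L_2}\le C\|\tilde\gamma^j\|$.

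(c) For a pair $\gamma=(k,\eta)$, let $k^\circ$ be the $q$-trace free part of the restriction of $k$ to $Q$. Put
$$\Lambda(\gamma)=8\pi^2\int_Qk^\circ(\nabla\rho,\nabla\sigma)\,dv_q=2\int_\Sigma e^{-A-B}k^\circ(\nabla\rho,\nabla\sigma)\,dv .$$
Since $|d\rho|\le Cr_c$ near the centre, we have $|d\rho||d\sigma|\le Cr^{-2}$ everywhere. As $r^{-2}e^{-A-B}\in L_{4/3}(\Sigma)$, it follows that $|\Lambda(\gamma)|\le C\|k\|_{L_4}$. We claim that
\begin{equation}\label{green}
\cU(\gamma_*,\gamma)=\Lambda(\gamma)-\int_\Sigma\dot N\,\cP\gamma\,dv
\end{equation}
for all smooth pairs $\gamma$ with compact support.

Both sides are continuous in $\gamma$ for the local $H^1$-norm, and the axes have capacity zero. So we may assume that $\gamma$ vanishes near the axes. On the support of $\gamma$, each member of our family is a smooth stationary vacuum metric. Hence $D\cV_{N_\ve}(g_\ve,Y_\ve)\gamma=0$ for all $\ve$, and differentiation gives
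$$\cU(\gamma_1,\gamma)=-\int_\Sigma\dot N\,\cP\gamma\,dv.$$
By \eqref{conformal}, at arbitrary data the derivative of $\cV_N$ in the direction $(2\sigma q,0)$ is $8\pi^2\int Ne^{A+B}\Delta_q\sigma\,dv_q$. Differentiate this in the direction $\gamma$. At the ring $\Delta_q\sigma=0$, and the variation of $\Delta_q\sigma\,dv_q$ is $-\dv_q(k^\circ(\nabla\sigma,\cdot))\,dv_q$. An integration by parts gives $\cU((2\sigma q,0),\gamma)=\Lambda(\gamma)$. This proves \eqref{green}.

By Sobolev's inequality, the metric parts of $\gamma^j$ converge to $k_*$ in $L_4$. Thus (b) and \eqref{green} yield
$$\lim_{j\to\infty}\cU(\gamma^j,\gamma^j)=\lim_{j\to\infty}\Lambda(\gamma^j)=\Lambda(\gamma_*).$$

(d) The metric $q_\ve$ is conformal to $d\rho_\ve^2+dz_\ve^2$, and $2\sigma q$ has no trace free part. In Weyl coordinates we therefore have
\begin{align*}
\frac{\Lambda(\gamma_*)}{8\pi^2}
&=\int_{\rho>0}\big\{(\partial_\rho\dot\rho-\partial_z\dot z)\,\partial_\rho\sigma+(\partial_z\dot\rho+\partial_\rho\dot z)\,\partial_z\sigma\big\}\,d\rho\,dz\\
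&=\int_{\rho>0}\big\{\dv(\dot\rho\nabla\sigma)-\partial_\rho(\sigma\,\partial_z\dot z)+\partial_z(\sigma\,\partial_\rho\dot z)\big\}\,d\rho\,dz .
\end{align*}
The boundary terms are integrals of the forms $\dot\rho*d\sigma$ and $\sigma\,d\dot z$, which we estimate in the metric $q$. The functions $\dot\rho,\dot z$ are Lipschitz on bounded sets, and $\dot\rho=0$ on all edges. So both forms are bounded near the three corners, and small arcs around these do not contribute. At infinity $\rho_\ve=r_1r_2(1+O(r^{-2}))$ and $dz_\ve=\pm*_\ve d\rho_\ve$. Hence $\dot\rho=O(1)$ and $d\dot z=O(r^{-1})$, and large arcs do not contribute either. What remains is
$$\frac{\Lambda(\gamma_*)}{8\pi^2}=\int_{\rho=0}\sigma\,\partial_z\dot z\,dz=\dot\ell_D+\int_H\sigma\,\partial_z\dot z\,dz .$$
The area element of $\Gamma$ along the family is $\kappa_\ve^{-1}dz_\ve\,d\phi\,d\psi$. So \eqref{area} says that $\partial_z\dot z+\sigma$ is constant on $H$. Taking mean values, we find
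$$\partial_z\dot z=\dot\ell_H/\ell_H+\beta-\sigma\quad\text{on }H.$$
This gives the identity in \eqref{limit}, and the sign follows from Lemma \ref{thermo}. The last assertion follows from \eqref{even} and Lemma \ref{primitive}.
\end{proof}

\section{The Growing Mode}

\subsection{The Critical Rate}
For $s\ge0$ consider the quadratic forms
$$\mathsf B_s(p)=\cE(Tp)+s^2\cE(p),\qquad p\in\cS_- .$$
They are nondecreasing in $s$ by Lemma \ref{kinetic}, and $\mathsf B_0$ takes negative values by Theorem \ref{negative}. Following \cite[Section 4.3]{PSW16}, we set
$$s_0=\sup\{s\ge0:\ \mathsf B_s(p)<0\text{ for some }p\in\cS_-\}.$$

To describe the future horizon, put $\mu=y+1/\nu$ and use ingoing coordinates $t_*=t+t_1(y)$, $\psi_*=\psi+\psi_1(y)$. In these $\bg$ extends smoothly across $\mu=0$; see \cite{CC10,ER02}. We choose them such that $t_1,\psi_1$ vanish outside a collar of the horizon, and the level sets of $t_*$ are spacelike. The exterior together with its future horizon is then $\R\times\Sigma_*$, where $\Sigma_*=\{t_*=0,\,\mu\ge0\}$. Norms refer to a stationary invariant Riemannian metric on $\R\times\Sigma_*$ which is Euclidean near infinity.

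\begin{theorem}\label{main}
Let $\bg$ be a black ring \eqref{ring}, \eqref{balance} with $1/2<\nu<1$. Then
\begin{itemize}
\item[(i)] $0<s_0<\infty$.
\item[(ii)] For each $s\in(0,s_0)$ there are a solution $p\in\cS$ of \eqref{lin}, a compact set $\mathcal K\subset\Sigma$ and $c>0$ such that
$$\|p+\cL_\xi\bg\|_{C^1(\{t\}\times\mathcal K)}\ge c\,e^{st}$$
for all $t\ge0$ and all smooth vector fields $\xi$ on $\cM$. The norm includes the first time derivative.
\item[(iii)] There is an invariant solution $h=e^{s_0t_*}u$ of \eqref{lin}, with $Tu=0$, which is not pure gauge on $\cM$. The tensor $u$ is smooth up to the future horizon and belongs to $H^m(\Sigma_*)$ for every $m$.
\end{itemize}
\end{theorem}

\begin{remarks}
(a) The data in (ii) vanish near $\Gamma$ and near infinity. So they leave the mass, the angular momenta and the horizon area unchanged to first order.

(b) Fatness is used only in Lemma \ref{thermo}. The denominator $2\nu-1$ there comes from $\partial_\nu\alpha$, which plays the role of the derivative of the equilibrium energy in \cite{PSW16}.
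\end{remarks}

The proof needs a substitute for the compact resolvent available in \cite{PSW16}. In harmonic gauge, \eqref{lin} becomes $\Box_Lh=0$, where $\Box_L$ is the Lichnerowicz wave operator. On stationary invariant tensors define
$$\mathsf P(s)u=e^{-st_*}\Box_L(e^{st_*}u).$$
Let $\|\cdot\|_m$ be the norm of $H^m=H^m(\Sigma_*)$. Let $\mathcal X^m$ be the completion of the invariant tensors in $H^{m+1}$ for the norm $\|u\|_m+\|\mathsf P(0)u\|_{m-1}$. Note that $\mathsf P(s)-\mathsf P(0)$ has order one.

\begin{lemma}\label{resolvent}
Let $m$ be large. On invariant tensors, $\mathsf P(s):\mathcal X^m\to H^{m-1}$ is invertible for large real $s$, and its inverse is meromorphic in ${\rm Re}\,s>0$.
\end{lemma}

\begin{proof}
We first show that for ${\rm Re}\,s>0$ there is a bounded set $\Sigma'\subset\Sigma_*$ with
\begin{equation}\label{apriori}
\|u\|_m\le C\big(\|\mathsf P(s)u\|_{m-1}+\|u\|_{H^{m-1}(\Sigma')}\big).
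\end{equation}
Since $\cL_{\partial_\psi}u=0$, in $\mu>0$ the operator acts as an elliptic one with the principal part of $\Delta_g$. Near infinity it is a small perturbation of $\Delta-s^2$, which is invertible on $\R^4$. So it suffices to treat smooth $u$ supported in a thin collar of the horizon.

Use a frame commuting with $\partial_t$ and $\partial_\psi$, and regard $u$ as a function on $[0,\mu_0)\times S^2$. After division by a positive function,
$$\mathsf P(s)=\mu\partial_\mu^2+(b_0+sb_1)\partial_\mu+\mathsf L .$$
Here $\mathsf L$ is a $\mu$-dependent operator on $S^2$ with the principal part of a Laplacian, and $b_0$ is a matrix independent of $s$. The scalar $b_1$ is positive, because $\nabla\mu$ is future directed on the future horizon.

Put $f=\mathsf P(s)u$, and let $\nabla'$ denote derivatives along $S^2$. Differentiate the equation $m-1$ times, and test with the same derivative of $u$. This gives
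\begin{equation}\label{tangential}
\|\nabla'u\|_{m-1}^2\le C(\|f\|_{m-1}+\|u\|_m)\|u\|_{m-1}.
\end{equation}
Next, $v=\partial_\mu^{m-1}u$ satisfies
$$\big\|\mu\partial_\mu^2v+(m-1+b_0+sb_1)\partial_\mu v+\mathsf Lv\big\|_0\le CM,$$
where $M=\|f\|_{m-1}+\|\nabla'u\|_{m-1}+\|u\|_{m-1}$. Test with $\partial_\mu v$ and take real parts. The first term gives $-\frac12\|\partial_\mu v\|_0^2$. The principal part of $\mathsf L$ gives a nonnegative integral over $\mu=0$, up to errors bounded by $CM(M+\|\partial_\mu v\|_0)$. For $m>\frac32+\sup|b_0|$ we conclude $\|\partial_\mu^mu\|_0\le CM$. With \eqref{tangential} this proves \eqref{apriori}.

By \eqref{apriori}, $\mathsf P(s)$ is semi-Fredholm for ${\rm Re}\,s>0$, so its index is constant there. The horizon is an outflow boundary, and the coefficients are stationary and bounded with all derivatives. The standard energy estimates for $\Box_L$ therefore bound the growth of solutions, in each $H^l$, by $e^{C_lt_*}$. This shows that $\mathsf P(s)$ is injective for large real $s$. It also shows that the range is dense for such $s$, by Laplace transformation of forward solutions with compactly supported sources. Hence $\mathsf P(s)$ is invertible there, the index is zero, and the analytic Fredholm theorem applies.
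\end{proof}

\subsection{Proof of Theorem \ref{main}}

\noindent
(a)\, Theorem \ref{negative} gives $s_0>0$. Let $0<s<s_0$, and choose $p\in\cS_-$ with $\mathsf B_s(p)<0$. Put
$$p_t=\tfrac12(\tau_t+\tau_{-t})p\in\cS_-,\qquad f(t)=\cE(\tau_tp,p)=\cE(p_t,p).$$
The function $f$ is smooth and even, with $f''(0)=-\cE(Tp)>s^2f(0)\ge0$. Since $\cE(p_t)=\frac12(f(0)+f(2t))$, Lemma \ref{kinetic} and the Cauchy--Schwarz inequality give
\begin{equation}\label{doubling}
2f(t)^2\le f(0)\big(f(0)+f(2t)\big).
\end{equation}
As $f\not\equiv0$, this forces $f(0)>0$. Normalize $f(0)=1$, and let $s_1=f''(0)^{1/2}>s$.

By \eqref{doubling}, $f(t)\ge\cosh a$ implies $f(2t)\ge\cosh2a$. For small $t>0$ we have $f(t)=\cosh(s_1t+o(t))$. Doubling $i$ times from $2^{-i}t$ and letting $i\to\infty$, we obtain
\begin{equation}\label{growth}
f(t)\ge\cosh(s_1t),\qquad t\ge0 .
\end{equation}
Let $\mathsf l(v)=\Omega(v,Tp)$, evaluated on $t=0$. This functional is defined for every smooth tensor $v$. It involves only $v$ and its first derivatives on a fixed compact set, and it vanishes on pure gauge. Since $f(t)=\mathsf l(\tau_t(p+\cL_\xi\bg))$, assertion (ii) follows from \eqref{growth}.

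\medskip

\noindent
(b)\, Bring $p$ into harmonic gauge $p'\in\cS$, by solving a wave equation with zero data for the gauge field. Let $v=\vartheta(t)p'$. Then $\Box_Lv$ and $D\Ric(v)$ have compact support in $\cM$. The tensor $v$ is the forward solution for the source $\Box_Lv$, so it is smooth up to the future horizon. For large $\varsigma$,
$$\hat v(\varsigma):=\int_\R e^{-\varsigma t}\tau_tv\,dt=e^{\varsigma t_*}\,\mathsf P(\varsigma)^{-1}\mathsf f(\varsigma),$$
where $\mathsf f$ is the Laplace transform of $\Box_Lv$ in $t_*$, an entire function. By Lemma \ref{resolvent}, $\hat v$ continues meromorphically to ${\rm Re}\,\varsigma>0$.

Up to an entire function, $\mathsf l(\hat v(\varsigma))$ equals $\int_0^\infty e^{-\varsigma t}f(t)\,dt$. The abscissa of convergence $s_*$ of this integral is finite, and $s_*\ge s_1$ by \eqref{growth}. By Landau's theorem, the Laplace transform of a nonnegative function is singular at its abscissa of convergence. So $s_*>s$ is a pole of $\mathsf l(\hat v)$, and hence of $\mathsf P^{-1}$. For fixed $m$ the positive poles of $\mathsf P^{-1}$ are bounded above, and $s<s_0$ was arbitrary. This proves (i).

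\medskip

\noindent
(c)\, The even and odd parts of $\tau_tTp$ are $Tp_t$ and $\frac d{dt}p_t$. Since $\mathsf B_{s_0}\ge0$,
$$0>\cE(Tp)=\cE(Tp_t)+\cE\big(\tfrac d{dt}p_t\big)\ge-s_0^2\,\cE(p_t)+\cE\big(\tfrac d{dt}p_t\big).$$
By the Cauchy--Schwarz inequality, $\frac d{dt}\cE(p_t)\le2s_0\cE(p_t)$. Hence $f(t)\le e^{s_0t}$, and $s<s_*\le s_0$. The poles of $\mathsf P^{-1}$ are isolated, so $s_*=s_0$ if $s$ is close to $s_0$. We fix such an $s$.

\medskip

\noindent
(d)\, Let $V$ be the span of the coefficients in the principal part of $\hat v$ at $s_0$. Its elements are $e^{s_0t_*}$ times polynomials in $t_*$, with coefficients in every $H^m$. They solve \eqref{lin}, because $D\Ric(\hat v)$ is entire. From $(T-\varsigma)\hat v(\varsigma)=0$ we see that $T-s_0$ maps $V$ into itself and is nilpotent there.

The pure gauge elements form a $T$-invariant subspace $V_0$. Since $\mathsf l(\hat v)$ has a pole at $s_0$, we have $V_0\neq V$. Hence there are $h_1\in V\setminus V_0$ and a smooth vector field $\xi$ on $\cM$ with
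$$(T-s_0)h_1=\cL_\xi\bg .$$
By averaging we may take $\xi$ invariant. Killing fields form a finite dimensional space, so the $T$-invariant space $\{\xi:\cL_\xi\bg\in V\}$ has finite dimension. Projecting onto its generalized eigenspace for $s_0$, we may assume that $\xi=e^{s_0t_*}\sum_it_*^i\xi_i$, a finite sum with $T\xi_i=0$.

\medskip

\noindent
(e)\, It remains to control $\xi$. The second derivative $\nabla^2\xi$ is a linear expression in the curvature applied to $\xi$ and in $\nabla(\cL_\xi\bg)$. So $(\xi,\nabla\xi)$ satisfies a linear ordinary differential equation along every curve, with source linear in $\nabla(\cL_\xi\bg)$. Integration along the $\mu$-lines shows that $\xi$ is smooth up to the future horizon.

Near infinity, in Cartesian components, the equation along $\partial_t$ has the form
$$(\partial_t-\mathsf M)(\xi,\nabla\xi)=\text{source}.$$
The matrix $\mathsf M$ is stationary, has bounded derivatives, and tends to a nilpotent matrix as $r\to\infty$. Since $s_0>0$, for large $r$ the operator $\partial_t-\mathsf M$ has a uniformly bounded inverse on $e^{s_0t}$ times polynomials of fixed degree. Thus $\xi_i\in H^m$ for all $m$.

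Finally, put $\xi'=e^{s_0t_*}\sum_it_*^{i+1}\xi_i/(i+1)$, so that $(T-s_0)\xi'=\xi$. Then $h=h_1-\cL_{\xi'}\bg$ is an invariant solution of \eqref{lin} with $Th=s_0h$. It is not pure gauge, and its restriction to $\Sigma_*$ lies in every $H^m$. This proves (iii).
\qed

\begin{thebibliography}{99}

\bibitem{AG94} C.~Amrouche, V.~Girault, Decomposition of vector spaces and application to the Stokes problem in arbitrary dimension. {\em Czechoslovak Math. J.} {\bf 44} (1994), 109--140.

\bibitem{AL05} G.~Arcioni, E.~Lozano-Tellechea, Stability and critical phenomena of black holes and black rings. {\em Phys. Rev. D} {\bf 72} (2005), 104021.

\bibitem{Ben21} G.~Benomio, The stable trapping phenomenon for black strings and black rings and its obstructions on the decay of linear waves. {\em Anal. PDE} {\bf 14} (2021), 2427--2496.

\bibitem{Bri59} D.~Brill, On the positive definite mass of the Bondi--Weber--Wheeler time-symmetric gravitational waves. {\em Ann. Physics} {\bf 7} (1959), 466--483.

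\bibitem{CC10} P.~T.~Chru\'sciel, J.~Cortier, Maximal analytic extensions of the Emparan--Reall black ring. {\em J. Differential Geom.} {\bf 85} (2010), 425--459.

\bibitem{Col21} S.~C.~Collingbourne, The Gregory--Laflamme instability of the Schwarzschild black string exterior. {\em J. Math. Phys.} {\bf 62} (2021), 032502.

\bibitem{Cor00} J.~Corvino, Scalar curvature deformation and a gluing construction for the Einstein constraint equations. {\em Comm. Math. Phys.} {\bf 214} (2000), 137--189.

\bibitem{EEV06} H.~Elvang, R.~Emparan, A.~Virmani, Dynamics and stability of black rings. {\em J. High Energy Phys.} {\bf 12} (2006), 074.

\bibitem{ER02} R.~Emparan, H.~S.~Reall, A rotating black ring solution in five dimensions. {\em Phys. Rev. Lett.} {\bf 88} (2002), 101101.

\bibitem{FH13} C.~J.~Fewster, D.~S.~Hunt, Quantization of linearized gravity in cosmological vacuum spacetimes. {\em Rev. Math. Phys.} {\bf 25} (2013), 1330003.

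\bibitem{FKT16} P.~Figueras, M.~Kunesch, S.~Tunyasuvunakool, End point of black ring instabilities and the weak cosmic censorship conjecture. {\em Phys. Rev. Lett.} {\bf 116} (2016), 071102.

\bibitem{FMR11} P.~Figueras, K.~Murata, H.~S.~Reall, Black hole instabilities and local Penrose inequalities. {\em Class. Quantum Grav.} {\bf 28} (2011), 225030.

\bibitem{Har04} T.~Harmark, Stationary and axisymmetric solutions of higher-dimensional general relativity. {\em Phys. Rev. D} {\bf 70} (2004), 124002.

\bibitem{HW13} S.~Hollands, R.~M.~Wald, Stability of black holes and black branes. {\em Comm. Math. Phys.} {\bf 321} (2013), 629--680.

\bibitem{LMP65} G.~Laval, C.~Mercier, R.~Pellat, Necessity of the energy principles for magnetostatic stability. {\em Nuclear Fusion} {\bf 5} (1965), 156--158.

\bibitem{PW15} K.~Prabhu, R.~M.~Wald, Black hole instabilities and exponential growth. {\em Comm. Math. Phys.} {\bf 340} (2015), 253--290.

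\bibitem{PSW16} J.~Pr\"uss, G.~Simonett, M.~Wilke, On thermodynamically consistent Stefan problems with variable surface energy. {\em Arch. Ration. Mech. Anal.} {\bf 220} (2016), 603--638.

\bibitem{SW15} J.~E.~Santos, B.~Way, Neutral black rings in five dimensions are unstable. {\em Phys. Rev. Lett.} {\bf 114} (2015), 221101.

\bibitem{ScW14} J.~S.~Schiffrin, R.~M.~Wald, Turning point instabilities for relativistic stars and black holes. {\em Class. Quantum Grav.} {\bf 31} (2014), 035024.

\bibitem{Vas13} A.~Vasy, Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces. {\em Invent. Math.} {\bf 194} (2013), 381--513.

\bibitem{War15} C.~M.~Warnick, On quasinormal modes of asymptotically anti-de Sitter black holes. {\em Comm. Math. Phys.} {\bf 333} (2015), 959--1035.

\end{thebibliography}

\end{document}
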